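# Orbits and weights in any characteristic

Claude

*Autonomous unpublished manuscript*

Let $G$ be a connected reductive group over an algebraically closed field $\mathbf k$, with maximal torus $T$ and Weyl group $W$. Let $V$ be a finite dimensional $G$-module and let $\mathcal N=\{x\in V;\ 0\in\overline{Gx}\}$ be its nullcone. The *type* of $(G,V)$ is the root datum of $G$ together with the weights of $T$ on $V$, counted with multiplicity. Pairs over fields of different characteristics can have the same type, and so can non-isomorphic modules over one field.

In [L1], Lusztig asks how much of Springer theory survives when the adjoint representation is replaced by the isotropy representation $\mathfrak p$ of a symmetric space $(G,K)$. He works in characteristic $0$ or large characteristic, and ends by asking what remains in small characteristic, especially $2$. We study this question for an arbitrary module $V$. In §3 we attach to a type a graded algebra $A$, generated by explicit operators on polynomials. Our main result is the following.

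**(A)** *$G$ has finitely many orbits on $V$ if and only if $\mathcal N=V$ and $A$ has finite global dimension. Both conditions depend only on the type. Hence if two pairs, over any two algebraically closed fields, have the same type and one has finitely many orbits, then so does the other.*

Thus a module with finitely many orbits in characteristic $0$ keeps this property modulo every prime, for every invariant lattice. Also, a module in characteristic $p$ has finitely many orbits if and only if its semisimplification does. The method gives three further results.

**(B)** *Assume that $\mathbf k=\bar{\mathbf F}_p$ and that $G$ has finitely many orbits on $\mathcal N$. Then the intersection cohomology complex of each orbit in $\mathcal N$ is a direct summand of a complex $I^+$ whose Ext algebra depends only on the type. So there is a Springer correspondence, embedding the set of orbits into a set which is the same in every characteristic.*

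**(C)** *If the nonzero weights of $V$ are the roots, each with multiplicity one, then $G$ has at most $|\mathrm{Irr}\,W|$ orbits on $\mathcal N$.*

**(D)** *For a symmetric space in any odd characteristic, (B) applies to $\mathfrak p$, and $\mathfrak F$-thin orbits exist exactly in the equal rank case. In characteristic $2$, a quasi-split symmetric space of equal rank has finitely many nilpotent orbits exactly when $G$ is of type $A$. In particular $(E_8,D_8)$ has infinitely many.*

Irreducible modules with finitely many orbits were classified in [Ka] in characteristic $0$ and in [GLMS] in general. The proof of (A) uses no classification and allows reducible modules. The nearest general statement I know is that sphericity is preserved in flat families [KnR].

For the adjoint and coadjoint representations, the finiteness in (C) is known by case by case arguments, partly on a computer [HS], [X]. Our proof is uniform, like the different proof of [L2] for unipotent classes. For graded Lie algebras in characteristic $0$ or large characteristic, (B) is part of [L3], [LY], which rely on $\mathfrak{sl}_2$-triples.

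## Contents

1. Notation.
2. Induction and restriction.
3. The algebra $A$.
4. Finite global dimension implies finiteness.
5. Example: nilpotent orbits in a Lie algebra.
6. A compactification of the diagonal.
7. Principal and negligible sheaves.
8. Finiteness implies finite global dimension.
9. Proof of (A).
10. A Springer correspondence for nullcones.
11. $\mathfrak F$-thin orbits.
12. Symmetric spaces.
13. Example: $(E_8,D_8)$ in characteristic $2$.
14. Final comments.

## 1. Notation

Except in §9 we take $\mathbf k=\bar{\mathbf F}_p$, where $p$ is any prime. We use $\bar{\mathbf Q}_l$-sheaves with $l\ne p$.

For a $G$-variety $X$, let $\mathcal D_G(X)$ be the bounded constructible derived category of the stack $X/G$. We write $\mathbf 1$ for the constant sheaf, $\mathbf D$ for Verdier duality, and $\mathrm{Hom}^*(\mathcal K,\mathcal K')=\bigoplus_i\mathrm{Hom}(\mathcal K,\mathcal K'[i])$. A *simple sheaf* is a simple perverse sheaf on $X/G$. A *constituent* of $\mathcal K$ is a composition factor of some ${}^pH^i\mathcal K$. Summands are understood up to shift.

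Our objects are defined over a large finite field $\mathbf F_q$, and simple sheaves are given weight $0$. We use weights and the decomposition theorem [BBD], [Su]. A graded Frobenius module is *pure* if its part of degree $i$ has weight $i$.

Let $S=H^*_T(\mathrm{point})$, the symmetric algebra on the characters of $T$. A nonzero object of $\mathcal D_T(\mathrm{point})$ has nonzero equivariant cohomology, as one sees in its lowest degree.

For a cocharacter $\lambda$ of $T$, let $V^\lambda$, $V^{\lambda\ge0}$, $V^{\lambda>0}$ be the sums of the weight spaces on which $\lambda$ is zero, nonnegative, positive. Let $P_\lambda$ be the parabolic subgroup defined by $\lambda$, with Levi subgroup $G_\lambda$. We recall two facts.

(a) *$\mathcal N$ is the union of the sets $G\cdot V^{\lambda>0}$, and $\mathcal N\cap V^T=0$.* See [Ke].

(b) *Let $D$ be a torus or a cyclic group of order prime to $p$, acting compatibly on $G$ and on a $G$-variety $X$. If $G$ has finitely many orbits on $X$, then $(G^D)^0$ has finitely many orbits on $X^D$.*

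This is due to Richardson [R]. Indeed, let $H$ be the reduced stabilizer of $x\in X^D$. The map $(\mathrm{Lie}\,G)^D\to(\mathrm{Lie}\,G/\mathrm{Lie}\,H)^D$ is onto, so $G^Dx$ is open in $(Gx)^D$.

## 2. Induction and restriction

Consider the maps
$$V^\lambda/G_\lambda\xleftarrow{\ \rho\ }V^{\lambda\ge0}/P_\lambda\xrightarrow{\ \pi\ }V/G .$$
Here $\rho$ is smooth and $\pi$ is proper. We set $\mathrm{Ind}_\lambda=\pi_*\rho^*$ and $\mathrm{Res}_\lambda=\rho_!\pi^*$. Up to shift, $\mathrm{Res}_\lambda$ is left adjoint to $\mathrm{Ind}_\lambda$. The functor $\mathrm{Ind}_\lambda$ takes simple sheaves to semisimple complexes.

The kernels of the roots and of the nonzero weights cut the space of real cocharacters into *chambers*. A cocharacter $\mu$ is *generic* if it lies in a chamber. In this case we set
$$U_\mu=V^{\mu>0},\qquad B_\mu=P_\mu,\qquad X_\mu=G\times^{B_\mu}U_\mu .$$
Let $I_\mu$ be the direct image of $\mathbf 1$ under the proper map $X_\mu\to V$, normalized to be self-dual and pure of weight $0$. It is supported on $\mathcal N$. These objects depend only on the chamber $C$ of $\mu$, and we also write $U_C,B_C,X_C,I_C$.

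Let $I=\bigoplus_CI_C$. A simple sheaf is *principal* if it is a summand of $I$.

Let $\mathcal K\in\mathcal D_G(V)$ have support meeting $V^T$ in at most $\{0\}$. This holds if $\mathcal K$ is supported on $\mathcal N$, or if $V^T=0$. We say that $\mathcal K$ is *negligible* if $H^*_c(U_\mu,\mathcal K)=0$ for all generic $\mu$. We show:

(a) *The following are equivalent: $\mathcal K$ is negligible; $\mathbf D\mathcal K$ is negligible; $\mathrm{Hom}^*(I,\mathcal K)=0$; $\mathrm{Hom}^*(\mathcal K,I)=0$. If $\mathcal K$ is a simple sheaf, then $H_c^*(U_\mu,\mathcal K)$, $\mathrm{Hom}^*(I,\mathcal K)$ and $\mathrm{Hom}^*(\mathcal K,I)$ are pure.*

Let $i:U_\mu\to V$ be the inclusion. Up to shift,
$$\mathrm{Hom}^*(I_\mu,\mathcal K)=H_T^*(U_\mu,i^!\mathcal K),\qquad \mathrm{Hom}^*(\mathcal K,I_\mu)=H^*_T(U_\mu,\mathbf Di^*\mathcal K).$$
So these vanish exactly when $H^*(U_\mu,i^!\mathcal K)$, respectively $H^*_c(U_\mu,\mathcal K)$, vanishes. The support of $\mathcal K$ meets $V^{\mu\ge0}$ inside $U_\mu$. Hence Braden's theorem [Br], [DG] gives a natural isomorphism
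$$H^*(U_\mu,i^!\mathcal K)\cong H^*_c(U_{-\mu},\mathcal K).$$
This proves the equivalences. For simple $\mathcal K$, the left side has weights $\ge0$ and the right side has weights $\le0$. So both are pure, and so are their equivariant versions. This proves (a). Braden's theorem is used in a similar way in [BY].

(b) *Let $Y\subset\mathcal N$ be closed, irreducible and $G$-stable. Then $H^*_c(U_\mu,IC(Y))\ne0$ for every generic $\mu$.*

Normalize $\mathcal K=IC(Y)$ to be $\mathbf 1$ on the smooth part of $Y$. We have $0\in Y$. The stalk $\mathcal K_0$ lies in degrees $\ge0$, has weights $\le0$, and contains the constant section $1$.

Consider the spectral sequence $S\otimes H^*(\mathcal K_0)\Rightarrow H_T^*(\mathcal K_0)$. The submodule $S\otimes1$ consists of cycles. In total degree $n$ it has weight $n$, while all terms of total degree $n-1$ have weights $<n$. So it survives, and $H_T^*(\mathcal K_0)$ has positive rank over $S$.

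Since $T$ has no fixed point in $U_\mu-\{0\}$, the localization theorem shows that the equivariant cohomology of $R\Gamma_c(U_\mu,\mathcal K)$ has the same rank. This proves (b).

(c) *Assume that $V^T=0$. Let $L_1$ be a simple sheaf for $(G_\lambda,V^\lambda)$. If $L_1$ is principal, then the summands of $\mathrm{Ind}_\lambda L_1$ are principal. If $L_1$ is negligible, then so is $\mathrm{Ind}_\lambda L_1$.*

Write $I'_\mu$ for the analogue of $I_\mu$ on $V^\lambda$. Up to shift, $\mathrm{Ind}_\lambda I'_\mu=I_{n\lambda+\mu}$ for $n\gg0$. This gives the first assertion.

For the second, compute $\mathrm{Res}_\lambda I_\mu$ by stratifying the flag variety by $P_\lambda$-orbits. The stratum through $B_{w\mu}$ contributes the compactly supported direct image of $\mathbf 1$ from
$$(V^{\lambda\ge0}\cap U_{w\mu})/(P_\lambda\cap B_{w\mu}).$$
This stack maps to $(V^\lambda\cap U_{w\mu})/(G_\lambda\cap B_{w\mu})$. The fibres are quotients of affine spaces by connected unipotent groups, so the contribution is a shift of $I'_{w\mu}$. By adjunction and (a), $\mathrm{Hom}^*(I_\mu,\mathrm{Ind}_\lambda L_1)=0$. This proves (c).

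## 3. The algebra $A$

For chambers $C,C'$, let $e(C,C')$ be the product of the weights of $V$ which are positive on $C$ and negative on $C'$, taken with multiplicity. Let $d(C,C')$ be the analogous product of roots.

Take a copy $S_C$ of $S$ for each chamber, with its grading shifted by $\dim X_C$. Let $A$ be the graded algebra of endomorphisms of $\bigoplus_CS_C$ generated by the following operators.

(i) Multiplication by an element of $S$ on a single $S_C$.

(ii) The maps $w:S_C\to S_{wC}$, for $w\in W$.

(iii) For adjacent chambers $C,C'$, the map $S_{C'}\to S_C$, $f\mapsto e(C,C')\,\partial f$. Here $\partial=(1-s_\alpha)/\alpha$ if the common wall is the kernel of a root $\alpha$, and $\partial=1$ otherwise.

This algebra is defined over $\mathbf Q$ and depends only on the type. We show:

(a) *$\mathrm{Hom}^*(I,I)\cong A$.*

Descriptions of this kind are found in [CG], [Sa], [We]. We check that only the type enters.

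By [CG, 8.6], $\mathrm{Hom}^*(I_{C'},I_C)$ is the equivariant Borel–Moore homology of $Z=X_C\times_VX_{C'}$. It maps $H^*_G(X_{C'})=S_{C'}$ to $S_C$ by convolution.

We have $Z=\bigsqcup_{w\in W}Z_w$, where $Z_w$ is a vector bundle with fibre $U_C\cap U_{wC'}$ over the orbit of $(B_C,B_{wC'})$. We order $W$ by the closure relations of these orbits. The homology of each $Z_w$ is pure and free of rank one over $S$. So the homology of $Z$ has an $S$-basis $(z_w)$, where $z_w$ is supported on $\bigcup_{y\le w}Z_y$ and restricts to the fundamental class of $Z_w$. By localization, $z_w$ acts as
$$\pm\frac{e(C,wC')}{d(C,wC')}\,w+\sum_{y<w}a_y\,y,\qquad a_y\in\mathrm{Frac}\,S.$$
Hence the action is faithful.

The operators (i) and (ii) come from Chern classes and from the isomorphisms $X_C\cong X_{wC}$. For (iii), let $\lambda$ be general in the common wall. Then $U_C\cap U_{C'}=V^{\lambda>0}$ is stable under $P_\lambda$. Up to sign, (iii) is the action of the class of
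$$G\times^{P_\lambda}(P_\lambda/B_C\times P_\lambda/B_{C'}\times V^{\lambda>0})\subset Z.$$

Finally, join $wC'$ to $C$ by a gallery crossing each hyperplane at most once. Compose $w$ with the operators (iii) along this gallery. The result has the same leading term as $\pm z_w$. So these composites form an $S$-basis, and (a) follows.

Since $I$ is semisimple, (a) gives:

(b) *The principal sheaves are in natural bijection with the simple graded $A$-modules, up to shift. Their multiplicities in the $I_C$ and the Ext groups between them depend only on the type.*

We also need:

(c) *Whether $\mathcal N=V$ depends only on the type.*

By 1(a), $\mathcal N=V$ exactly when some $X_C\to V$ is onto. This holds exactly when $1$ lies in the image of the Gysin map $H^*_G(X_C)\to H^*_G(V)$. Indeed, if $X_C\to V$ is onto, a suitable power of a relatively ample class maps to a nonzero constant. If it is not onto, the image lies in positive degrees.

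By localization, the Gysin map is $f\mapsto\pm\sum_ww(fe/d)$. Here $e$ is the product of the weights of $V/U_C$ and $d$ is the product of the roots of $B_C$. This proves (c).

## 4. Finite global dimension implies finiteness

We show:

(a) *Assume that $A$ has finite global dimension. Then each simple sheaf $L$ supported on $\mathcal N$ is principal or negligible. The number of orbits in $\mathcal N$ is at most the number of simple graded $A$-modules up to shift.*

For any complex $\mathcal K$, the $A$-module $\mathrm{Hom}^*(I,\mathcal K)$ is finitely generated, since it is finite over $S^W$. Starting from $\mathcal K_0=L$, we construct distinguished triangles
$$\mathcal K_{j+1}\to Q_j\to\mathcal K_j\to\mathcal K_{j+1}[1].$$
Here $Q_j$ is a finite sum of shifts of $I$, chosen so that $\mathrm{Hom}^*(I,Q_j)\to\mathrm{Hom}^*(I,\mathcal K_j)$ is onto.

The modules $\mathrm{Hom}^*(I,\mathcal K_j)$ are the successive syzygies of $\mathrm{Hom}^*(I,L)$, so one of them is projective. At that stage we take $Q_j$ to be a summand of a sum of shifts of $I$, with $\mathrm{Hom}^*(I,Q_j)\cong\mathrm{Hom}^*(I,\mathcal K_j)$. We obtain a distinguished triangle
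$$\mathcal K'\to L\to\mathcal K''\to\mathcal K'[1]$$
in which $\mathcal K'$ has principal constituents and $\mathrm{Hom}^*(I,\mathcal K'')=0$.

By 2(a) we also have $\mathrm{Hom}^*(\mathcal K'',I)=0$. So the last map of the triangle is zero, and $L\cong\mathcal K'\oplus\mathcal K''$. Since $L$ is indecomposable, it is principal or negligible.

By 2(b), $IC(\bar{\mathcal O})$ is not negligible for any orbit $\mathcal O\subset\mathcal N$. So these sheaves are principal. They are pairwise non-isomorphic, and (a) follows from 3(b).

## 5. Example: nilpotent orbits in a Lie algebra

Assume that the nonzero weights of $V$ are the roots, each with multiplicity one. The chambers are then the Weyl chambers, and the operators 3(iii) are $\pm(1-s_\alpha)$. Hence $A$ is a matrix algebra over $S\rtimes W$.

This algebra has finite global dimension, and its simple graded modules are indexed by $\mathrm{Irr}\,W$. So (C) follows from 4(a). It applies to $\mathfrak g=\mathrm{Lie}\,G$ and to $\mathfrak g^*$, for every $p$ and every isogeny type.

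The algebra $A$ does not change if weights are replaced by positive multiples. So the argument also covers the exotic nilpotent cone of [K1].

## 6. A compactification of the diagonal

In §§6–8 we assume that $G$ has finitely many orbits on $V$. The homotheties form a connected group permuting these orbits, so they preserve each orbit. Hence $\mathcal N=V$ and $V^T=0$. By 1(b), each $G_\lambda$ has finitely many orbits on $V^\lambda$. Every simple sheaf on $(V\times V)/(G\times G)$ is an external product of simple sheaves.

A simple sheaf on $V$ is *induced* if it is a summand of $\mathrm{Ind}_\lambda L_1$ for some $\lambda\ne0$ and some simple sheaf $L_1$. Let $\Delta:V/G\to V/G\times V/G$ be the diagonal. We show:

(a) *If $L\boxtimes L'$ is a constituent of the cone of $\Delta_!\mathbf 1\to\Delta_*\mathbf 1$, then $L$ is induced.*

The idea of comparing $\Delta_!$ and $\Delta_*$ in this way is taken from [G], [GY]. The degeneration used below is Drinfeld's, see [DG].

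Choose a $G$-module $E$ such that $G\to\mathrm{End}(E)$ is a closed embedding. Choose also an irreducible $G$-module $E'$ with regular highest weight. Let $\bar G$ be the closure of the image of
$$G\to\mathbf P(\mathrm{End}(E)\oplus\mathbf k)\times\mathbf P(\mathrm{End}(E'))\times\mathrm{Gr}(V\oplus V),\qquad g\mapsto([g,1],[g],\text{graph of }g).$$
This is a projective variety containing $G$ as an open subset. The action $(g_1,g_2)\cdot g=g_2gg_1^{-1}$ extends to it.

Let $z_\lambda=\lim_{t\to0}\lambda(t)\in\bar G$. There are only finitely many such points. By the Cartan decomposition of $G(\mathbf k((t)))$, each point of $\bar G-G$ lies in the orbit of some $z_\lambda$ with $\lambda\ne0$.

The second component of $z_\lambda$ is the projection onto the lowest $\lambda$-weight space of $E'$. Its kernel is stable under $P_\lambda$. It is stable under no larger parabolic subgroup, because the extremal weights of $E'$ are regular. So the stabilizer $\Gamma$ of $z_\lambda$ is contained in $P_\lambda\times G$. The third component of $z_\lambda$ is
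$$\mathcal W_\lambda=\{(x,y)\in V^{\lambda\ge0}\times V^{\lambda\le0};\ x,y\text{ have the same component in }V^\lambda\}.$$

Let $\mathcal W\subset\bar G\times V\times V$ be the tautological vector bundle, and let $j:\mathcal W|_G\to\mathcal W$ be the inclusion. The projection $\phi:\mathcal W\to V\times V$ is proper, and $\phi j$ gives $\Delta$ after division by $G\times G$. So the cone in (a) is the direct image under $\phi$ of the cone of $j_!\mathbf 1\to j_*\mathbf 1$.

By smooth base change, the latter cone is the inverse image of an equivariant complex on $\bar G-G$. We filter it by orbits. The cone in (a) is then an iterated extension of complexes of the following form: the compactly supported direct image, along
$$\mathcal W_\lambda/\Gamma\to V^{\lambda\ge0}/P_\lambda\times V/G\to V/G\times V/G,$$
of a complex pulled back from $\mathrm{point}/\Gamma$. Here $\lambda\neq0$.

Now $\mathcal W_\lambda$ contains the $\Gamma$-stable subspace $V^{\lambda>0}\times0$. Hence the first of these two maps is a base change of
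$$(\mathcal W_\lambda/V^{\lambda>0})/\Gamma\to V^\lambda/P_\lambda\times V/G.$$
The unipotent radical of $P_\lambda$ acts trivially on $V^\lambda$, so $\mathcal D_{P_\lambda}(V^\lambda)=\mathcal D_{G_\lambda}(V^\lambda)$, and likewise after taking the product with $V/G$. Each of our complexes is therefore of the form $(\mathrm{Ind}_\lambda\boxtimes\mathrm{id})\mathcal K$ with $\mathcal K\in\mathcal D_{G_\lambda\times G}(V^\lambda\times V)$. The constituents of $\mathcal K$ are external products, and (a) follows.

## 7. Principal and negligible sheaves

Let $X$ be any $G$-variety with finitely many orbits. Let $\mathcal V(X)$ be the $\mathbf Q((v^{-1}))$-vector space with basis the simple sheaves. For a mixed complex $\mathcal K$ we define $[\mathcal K]\in\mathcal V(X)$ as follows: each constituent $L$ of weight $w$ in ${}^pH^i\mathcal K$ contributes $(-1)^{i+w}v^wL$. This is additive in distinguished triangles. The same rule, applied over a point, defines a bilinear form on $\mathcal V(X)$:
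$$b(\mathcal K,\mathcal K')=[H^*_c(X/G,\mathcal K\otimes\mathcal K')]\in\mathbf Z((v^{-1})).$$

For simple $L,L'$, the space $H^i_c(X/G,\mathbf DL\otimes L')$ has weights $\le i$ and is dual to $\mathrm{Hom}(L',L[-i])$. Hence
$$b(\mathbf DL,L')\in\delta_{L,L'}+v^{-1}\mathbf Z[[v^{-1}]].$$
In particular $b$ is nondegenerate.

We return to the setting of §6 and show:

(a) *Each simple sheaf $L$ on $V$ is principal or negligible.*

We use induction on the rank of $G$. In rank $0$ we have $V=0$ and there is nothing to prove.

Assume first that $L$ is a summand of $\mathrm{Ind}_\lambda L_1$ with $\lambda\ne0$. The image of $\lambda$ is a central torus of $G_\lambda$ acting trivially on $V^\lambda$. Dividing by it changes neither the simple sheaves nor the meaning of "principal" and "negligible". So $L_1$ is principal or negligible by induction, and we conclude by 2(c).

Assume now that $L$ is not induced. Write
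$$[\Delta_!\mathbf 1]=\sum n_{L',L''}\,L'\boxtimes L''.$$
For any mixed $\mathcal K$ we have $\mathcal K=\mathrm{pr}_{1!}(\Delta_!\mathbf 1\otimes\mathrm{pr}_2^*\mathcal K)$. Therefore
$$[\mathcal K]=\sum_{L',L''}n_{L',L''}\,b(L'',\mathcal K)\,L'.\tag{b}$$
So the matrix $n$ is inverse to the matrix of $b$. In particular $n_{L,\mathbf DL}\ne0$.

The sheaf ${}^pH^i\Delta_!\mathbf 1$ has weights $\le i$. Since $V$ is smooth, ${}^pH^i\Delta_*\mathbf 1$ has weights $\ge i$. By 6(a), the kernel and cokernel of the map between them have no constituent $L\boxtimes L''$. So every such constituent of ${}^pH^i\Delta_!\mathbf 1$ has weight exactly $i$. It follows that each $n_{L,L''}$ has nonnegative coefficients.

By the purity in 2(a), $b(L'',I_\mu)$ also has nonnegative coefficients. It vanishes only if $H_c^*(U_\mu,L'')=0$.

Now take $\mathcal K=I_\mu$ in (b). Up to shift $I_\mu=\mathrm{Ind}_\mu\mathbf 1$, so the coefficient of $L$ is zero:
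$$\sum_{L''}n_{L,L''}\,b(L'',I_\mu)=0 .$$
There can be no cancellation in this sum. Hence $b(\mathbf DL,I_\mu)=0$ for all generic $\mu$. Thus $\mathbf DL$ is negligible, and so is $L$. This proves (a).

By (a) and 2(a), $\mathcal D_G(V)$ is the orthogonal direct sum of two subcategories, consisting of the complexes with principal constituents and of those with negligible constituents. The same holds for mixed complexes.

## 8. Finiteness implies finite global dimension

We show:

(a) *Let $\mathcal K$ be a mixed complex with principal constituents such that $\mathrm{Hom}^*(I,\mathcal K)$ is pure. Then this $A$-module has finite projective dimension.*

We construct triangles $\mathcal K_{j+1}\to Q_j\to\mathcal K_j\xrightarrow{\delta_j}\mathcal K_{j+1}[1]$ as in §4, with $\mathcal K_0=\mathcal K$, but now over $\mathbf F_q$. To do this we take $Q_j=I\otimes M_j$, where $M_j$ is a finite dimensional, graded, Frobenius-stable generating subspace of $\mathrm{Hom}^*(I,\mathcal K_j)$. The evaluation map $Q_j\to\mathcal K_j$ is Frobenius invariant, so it descends to $\mathbf F_q$. By induction on $j$, each $Q_j$ is pure of weight $0$ and each $\mathrm{Hom}^*(I,\mathcal K_j)$ is pure.

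The complex $\mathcal K_0$ is an iterated extension of finitely many pure complexes with principal constituents. If one of them has weight $w$, then its morphisms to $\mathcal K_{n+1}[n+1]$ have weight $n+1-w$. So for $n\gg0$ the space $\mathrm{Hom}(\mathcal K_0,\mathcal K_{n+1}[n+1])$ has only positive weights. Its Frobenius invariant element $\delta_n\cdots\delta_0$ is therefore zero.

For $j<n$, consider composition with $\delta_j$:
$$\mathrm{Hom}(\mathcal K_{j+1}[1],\mathcal K_{n+1}[n+1-j])\to\mathrm{Hom}(\mathcal K_j,\mathcal K_{n+1}[n+1-j]).$$
Its kernel is a quotient of $\mathrm{Hom}(Q_j,\mathcal K_{n+1}[n-j])$, which has weight $n-j>0$. So it is injective on Frobenius invariants. Taking $j=0,\dots,n-1$ in turn, we get $\delta_n=0$.

Thus $\mathcal K_n$ is a summand of $Q_n$, and the $n$-th syzygy is projective. This proves (a).

(b) *$A$ has finite global dimension.*

The group $G\times G$ has finitely many orbits on $V\times V$. The corresponding complex is $I\boxtimes I$, with Ext algebra $A\otimes A$. Let $\mathcal K$ be the principal part (§7) of $\Delta_*\mathbf D\mathbf 1$. Then
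$$\mathrm{Hom}^*(I\boxtimes I,\mathcal K)=\mathrm{Hom}^*(I,\mathbf DI)=A .$$
This is pure. When we identify $A$ with $A^{\mathrm{op}}$ by Verdier duality, it becomes the diagonal bimodule. By (a), it has a finite resolution by projective bimodules. Tensoring this resolution with an arbitrary $A$-module proves (b).

Kato [K2] proves finiteness of the global dimension for certain Ext algebras, under hypotheses which include pointwise purity and the presence of all simple sheaves. No such hypothesis is needed here.

## 9. Proof of (A)

Let $\mathbf k=\bar{\mathbf F}_p$. If $G$ has finitely many orbits on $V$, then $\mathcal N=V$ by §6 and $A$ has finite global dimension by 8(b). The converse is 4(a). Both conditions depend only on the type, by the definition of $A$ and by 3(c).

Now let $\mathbf k$ be any algebraically closed field. The pair $(G,V)$ comes from a split reductive group and a module over a finitely generated subring $R$ of $\mathbf k$. By 1(a), the nullcone is compatible with specialization.

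Let $Y$ be $V$ or $\mathcal N$. The number of orbits on $Y$ is finite if and only if $\{(g,y)\in G\times Y;\ gy=y\}$ has dimension at most $\dim G$. This is a constructible condition on $\mathrm{Spec}\,R$. When it holds, representatives of the orbits can be spread out as well. So there is a geometric closed fibre of the same type and with the same number of orbits, finite or infinite. This proves (A), and extends (C) to all $\mathbf k$.

We can apply (A) to $G\times GL_r$ acting on $V\otimes\mathbf k^r$. We see that whether $G$ has finitely many orbits on the subspaces of $V$ of dimension $\le r$ also depends only on the type.

## 10. A Springer correspondence for nullcones

Let $\tilde G=G\times\mathbf G_m$, where $t\in\mathbf G_m$ acts on $V$ by $t^{-1}$. We apply §§2–3 to $(\tilde G,V)$. This pair has no zero weight, and its nullcone is all of $V$. The symbol $\mathcal N$ still denotes the nullcone for $G$.

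A cocharacter $\xi=(\lambda,c)$ is *positive* if $c>0$ and *negative* if $c<0$. For positive $\xi$ we have $V^{\xi\ge0}\subset\mathcal N$. Let $I^+$ be the sum of the $I_C$ over the chambers containing a positive cocharacter. By 3(a), $\mathrm{Hom}^*(I^+,I^+)$ depends only on the type.

The following statement contains (B).

(a) *Assume that $G$ has finitely many orbits on $\mathcal N$. Then each $\tilde G$-equivariant simple sheaf on $\mathcal N$ is either a summand of $I^+$ or negligible. For each orbit $\mathcal O\subset\mathcal N$, the sheaf $IC(\bar{\mathcal O})$ is a summand of $I^+$.*

As in §6, each orbit in $\mathcal N$ is stable under homotheties. For positive $\xi$, the group $\tilde G_\xi$ has finitely many orbits on $V^\xi$, by 1(b).

We claim that each simple sheaf on $\mathcal N$ is a summand of some $\mathrm{Ind}_\xi L_1$ with $\xi$ positive. Suppose not. Then there is a nonzero $f\in\mathcal V(\mathcal N)$ which is orthogonal under $b$ to all these complexes. By the projection formula and the nondegeneracy of $b$ on $V^\xi$, we have $\mathrm{Res}_\xi f=0$ for all positive $\xi$.

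Express $f$ in terms of local systems on orbits, extended by zero. Let $\mathcal O$ be maximal among the orbits that occur, and let $x\in\mathcal O$. The stabilizer $H$ of $x$ in $\tilde G$ maps onto $\mathbf G_m$. So a maximal torus $T_H$ of $H$ has a cocharacter with $c>0$. Summing its conjugates under $N_H(T_H)$, we get a positive cocharacter $\xi$ centralized by $N_H(T_H)$. Then $H\cap\tilde G_\xi$ meets every component of $H$. After conjugating $x$, we may assume that $\xi$ lies in the chosen maximal torus of $\tilde G$.

The stalk of $\mathrm{Res}_\xi f$ at $x$ is computed by compactly supported cohomology on $x+V^{\xi>0}$. An orbit which meets this set has $x$ in its closure, so only $\mathcal O$ contributes. The intersection $\mathcal O\cap(x+V^{\xi>0})$ is a Białynicki-Birula cell of the smooth variety $\mathcal O$, hence an affine space. An equivariant local system on $\mathcal O$ is constant on this cell.

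So, up to a power of $v$, the stalk of $\mathrm{Res}_\xi f$ at $x$ is the stalk of $f$ at $x$, viewed as a virtual representation of $\pi_0(H\cap\tilde G_\xi)$. This is nonzero, because that group maps onto $\pi_0(H)$. This contradiction proves the claim.

By 7(a), the sheaf $L_1$ in the claim is principal or negligible. Since $n\xi+\mu$ is positive for $n\gg0$, the first assertion of (a) follows from 2(c) and its proof. The second then follows from 2(b).

The correspondence can exchange local systems for orbits. For example, let $GL_2$ act on symmetric bilinear forms in two variables. There are four principal sheaves. For $p\ne2$ they come from the three orbits and from the nontrivial local system on the open orbit. For $p=2$ that local system disappears, and the orbit of nonzero alternating forms takes its place.

## 11. $\mathfrak F$-thin orbits

Assume that $G$ has finitely many orbits on $\mathcal N$ and on the nullcone $\mathcal N^*$ of $V^*$. Let $\mathfrak F$ be the Fourier transform. Following [L1, §8], an orbit $\mathcal O\subset\mathcal N$ is *$\mathfrak F$-thin* if $\mathfrak F(IC(\bar{\mathcal O}))$ is supported on $\mathcal N^*$. We show:

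(a) *A simple summand $L$ of $I^+$ has Fourier transform supported on $\mathcal N^*$ if and only if it is also a summand of $I_\xi$ for some negative generic $\xi$. This condition depends only on the type.*

Give $V^*$ the dual action of $\tilde G$. For generic $\xi$, the annihilator of $V^{\xi>0}$ is $(V^*)^{\xi>0}$. So $\mathfrak F$ takes $I_\xi$ to the analogous complex on $V^*$, up to shift. On $V^*$ the roles of positive and negative cocharacters are exchanged. This gives the "if" part.

Conversely, $\mathfrak F(L)$ is principal, hence not negligible. If it is supported on $\mathcal N^*$, we apply 10(a) to $V^*$. The last assertion follows from 3(b).

(b) *There is an $\mathfrak F$-thin orbit if and only if $V^T=0$.*

Let $\mu$ be a generic cocharacter of $T$. If $V^T=0$, then $(n\mu,1)$ and $(n\mu,-1)$ lie in the same chamber for $n\gg0$. The set $G\cdot U_\mu$ is the closure of an orbit $\mathcal O$, and $IC(\bar{\mathcal O})$ is a summand of the corresponding complex. So $\mathcal O$ is $\mathfrak F$-thin by (a).

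Now assume $V^T\ne0$, and let $\mathcal O\subset\mathcal N$ be any orbit. The complex $\mathrm{Res}_\mu IC(\bar{\mathcal O})$ on $V^T$ is supported at $0$, and it is nonzero by 2(b). Restriction commutes with $\mathfrak F$ up to shift, since it is defined by a linear correspondence whose dual has the same form. So $\mathrm{Res}_\mu\mathfrak F(IC(\bar{\mathcal O}))$ has support $(V^*)^T\neq0$. By 1(a), $\mathcal O$ is not $\mathfrak F$-thin. This proves (b).

## 12. Symmetric spaces

Let $\theta$ be an automorphism of $G$ of order $m$ prime to $p$. Let $K=(G^\theta)^0$, and let $\mathfrak p\subset\mathfrak g$ be an eigenspace of $\theta$. By (C) and 1(b), $K$ has finitely many nilpotent orbits on $\mathfrak p$ and on $\mathfrak p^*$. So §§10–11 apply to $(K,\mathfrak p)$, even when $p$ is a bad prime.

Take $m=2$, with $\mathfrak p$ the $(-1)$-eigenspace. The centralizer in $G$ of a maximal torus of $K$ is a maximal torus of $G$. Hence $\mathfrak p$ has no zero weight exactly when $G$ and $K$ have the same rank. With 11(b), this proves the first sentence of (D). The necessity of equal rank was suggested in [L1, §8]; see also [L4] for large $p$.

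The following holds for all $p$.

(a) *Let $(G,V)$ have the type of some pair with finitely many orbits on its nullcone. Then only finitely many orbits in $\mathcal N$ are stable under homotheties.*

As in §10, such an orbit meets $V^\xi$ for some positive $\xi$. There are only finitely many pairs $(\tilde G_\xi,V^\xi)$. For the other pair of the same type, each of the corresponding pairs has finitely many orbits, by 1(b) and §9. By (A), the same is true for $(G,V)$. This proves (a).

By [KR], (a) applies to the symmetric spaces in characteristic $2$ defined in [L1, §18].

## 13. Example: $(E_8,D_8)$ in characteristic $2$

Let $p=2$. Fix a Borel subgroup $B\supset T$, with unipotent radical having Lie algebra $\mathfrak n$. Let $\mathfrak g_h$ be the sum of the root spaces of height $h$.

The quasi-split symmetric space of equal rank is the pair $(G,K)$, where $K$ is generated by $T$ and the root subgroups of even height. Here $\mathfrak p=\mathfrak g/\mathrm{Lie}\,K$ is identified with $\bigoplus_{h\text{ odd}}\mathfrak g_h$. For $G$ of type $E_8$, the group $K$ is of type $D_8$; this is the example proposed in [L1, §18]. We show:

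(a) *$K$ has finitely many nilpotent orbits on $\mathfrak p$ if and only if all simple factors of $G$ are of type $A$.*

In type $A$, the orbits are the classes of nilpotent representations of a cyclic quiver with two vertices. These are finite in number over any field (see [L1, §9]).

Otherwise the Dynkin diagram contains a subdiagram of type $B_2$, $G_2$ or $D_4$. Let $(x_\alpha)$ be Chevalley root vectors and let $e=\sum_{\alpha\text{ simple}}x_\alpha$. We claim that
$$[e,\mathfrak g_2]\ne\mathfrak g_3 .$$
By projecting onto the roots supported on the subdiagram, it is enough to check this in the three cases.

In types $B_2$ and $G_2$, let $\alpha$ be the short simple root and $\beta$ the long one. Then $\mathfrak g_2$ and $\mathfrak g_3$ are lines, and $[e,x_{\alpha+\beta}]=\pm2x_{2\alpha+\beta}=0$.

In type $D_4$, both spaces have dimension $3$. Modulo $2$, the matrix of $\mathrm{ad}\,e$ is the incidence matrix of a triangle, which is singular. This proves the claim.

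For $y\in\mathfrak g_3$, the element $e+y$ lies in the nullcone of $\mathfrak p$. Suppose that $k\in K$ carries $e+y$ to $e+y'$. The element $e+y\in\mathfrak n$ has nonzero components along all simple roots, and its image lies in $\mathfrak n$. By the Bruhat decomposition, $k\in B$.

Write $k=tu$, where $t\in T$ and $u$ is a product of root elements of positive even height. Comparing components of height $1$ shows that $t$ is central. Comparing components of height $3$ then gives $y'-y\in[e,\mathfrak g_2]$.

So the infinitely many cosets in $\mathfrak g_3/[e,\mathfrak g_2]$ give distinct orbits. This proves (a), and completes the proof of (D).

## 14. Final comments

By §13, finiteness of the number of orbits on the nullcone is not determined by the type, so (A) has no analogue for $\mathcal N$. What the type does determine is the finiteness in 12(a), and the Ext algebra of $I^+$.

We have not decided which of the remaining symmetric spaces in characteristic $2$ have finitely many nilpotent orbits. Nor have we classified the negligible simple sheaves, whose number does depend on $p$.

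## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BY] R. Bezrukavnikov, A. Yom Din, *On parabolic restriction of perverse sheaves*, Publ. RIMS 57 (2021).

[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[CG] N. Chriss, V. Ginzburg, *Representation theory and complex geometry*, Birkhäuser, 1997.

[DG] V. Drinfeld, D. Gaitsgory, *On a theorem of Braden*, Transform. Groups 19 (2014).

[G] D. Gaitsgory, *A "strange" functional equation for Eisenstein series and miraculous duality on the moduli stack of bundles*, Ann. Sci. ENS 50 (2017).

[GY] D. Gaitsgory, A. Yom Din, *An analog of the Deligne–Lusztig duality for $(\mathfrak g,K)$-modules*, Adv. Math. 333 (2018).

[GLMS] R. Guralnick, M. Liebeck, D. Macpherson, G. Seitz, *Modules for algebraic groups with finitely many orbits on subspaces*, J. Algebra 196 (1997).

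[HS] D. Holt, N. Spaltenstein, *Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic*, J. Austral. Math. Soc. 38 (1985).

[Ka] V. Kac, *Some remarks on nilpotent orbits*, J. Algebra 64 (1980).

[K1] S. Kato, *An exotic Deligne–Langlands correspondence for symplectic groups*, Duke Math. J. 148 (2009).

[K2] S. Kato, *An algebraic study of extension algebras*, Amer. J. Math. 139 (2017).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[KnR] F. Knop, G. Röhrle, *Spherical subgroups in simple algebraic groups*, Compos. Math. 151 (2015).

[KR] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).

[L1] G. Lusztig, *From groups to symmetric spaces*, Contemp. Math. 557 (2011).

[L2] G. Lusztig, *On the finiteness of the number of unipotent classes*, Invent. Math. 34 (1976).

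[L3] G. Lusztig, *Study of perverse sheaves arising from graded Lie algebras*, Adv. Math. 112 (1995).

[L4] G. Lusztig, *Study of antiorbital complexes*, Contemp. Math. 557 (2011).

[LY] G. Lusztig, Z. Yun, *$\mathbf Z/m$-graded Lie algebras and perverse sheaves, I*, Represent. Theory 21 (2017).

[R] R. W. Richardson, *Finiteness theorems for orbits of algebraic groups*, Indag. Math. 47 (1985).

[Sa] J. Sauter, *Generalized quiver Hecke algebras*, preprint, 2013.

[Su] S. Sun, *Decomposition theorem for perverse sheaves on Artin stacks over finite fields*, Duke Math. J. 161 (2012).

[We] B. Webster, *Koszul duality between Higgs and Coulomb categories $\mathcal O$*, preprint, 2016.

[X] T. Xue, *Nilpotent coadjoint orbits in small characteristic*, J. Algebra 397 (2014).
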